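\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{emf}[thm]{}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\eps{\varepsilon}

\begin{document}

\title[Positive Isotropic Curvature on $S^1\times S^3$]
{Components of the Space of Metrics of Positive Isotropic Curvature on
$S^1\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B.-L.~Chen and X.-T.~Huang proved that the metrics of positive isotropic
curvature on $S^1\times S^3$, taken up to diffeomorphism, form a connected
space. Here it is shown that the space of the metrics themselves has
infinitely many components. Modulo diffeomorphisms supported in a ball, we
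identify these components with the isotopy classes of nonseparating
$3$-spheres.
\end{abstract}

\maketitle

Manifolds, submanifolds and isotopies are smooth throughout. A sphere is an
embedded $S^3$, and a ball is an embedded closed $4$-disc.

\section{Introduction}
Take a closed manifold and a curvature condition, and ask whether any two
metrics satisfying the condition can be joined by a path of such metrics. For
positive scalar curvature on an orientable $3$-manifold they can.
F.~Marques~\cite{Marques} proved this up to diffeomorphism, and R.~Bamler and
B.~Kleiner~\cite{BKcontr} showed that the space of such metrics is empty or
contractible. Both proofs use the Ricci flow through singularities. In
dimension four the flow has an equally simple structure under the condition of
positive isotropic curvature, which is due to M.~Micallef and
J.~Moore~\cite{MM}. The $4$-manifolds admitting such metrics were classified
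in~\cite{Hamilton}, \cite{CZ} and~\cite{CTZ}. B.-L.~Chen and
X.-T.~Huang~\cite{CH} obtained the analogue of the theorem of Marques for many
of them, including $S^1\times S^3$. Their theorem concerns the quotient by the
diffeomorphism group, and leaves open whether the space of metrics itself is
connected.

We show that for $S^1\times S^3$ this space has infinitely many components.
Thus the theorem of Bamler and Kleiner has no counterpart for positive
isotropic curvature in dimension four. The reason is that the Ricci flow has to
destroy the fundamental group, and before doing so it develops a thin
nonseparating neck. We carry the cross-section of this neck back to the initial
manifold and prove that its isotopy class does not change when the initial
metric is deformed. By the work of R.~Budney and D.~Gabai~\cite{BG}, this
invariant takes infinitely many values.

The invariant is close to being complete. Two metrics have the same invariant
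exactly when one of them can be deformed to the image of the other under a
diffeomorphism supported in a ball.

The main analytic result that we rely on is the uniqueness of the flow through
singularities. It was proved in dimension three by Bamler and
Kleiner~\cite{BKuniq}, for the flows constructed by Kleiner and
J.~Lott~\cite{KL}, and was extended to positive isotropic curvature by
R.~Haslhofer~\cite{Haslhofer}.

The idea of producing new components by applying diffeomorphisms to a single
metric goes back to N.~Hitchin~\cite{Hitchin}. D.~Ruberman~\cite{Ruberman}
combined it with Seiberg--Witten theory to disconnect the spaces of metrics of
positive scalar curvature on certain simply connected $4$-manifolds. Those
manifolds carry no metrics of positive isotropic curvature.

\section{Positive Isotropic Curvature and the Ricci Flow}
\subsection{Basic facts and definitions.}
A metric on a $4$-manifold has {\em positive isotropic curvature\/} (is
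{\em PIC\/}) if
$$R_{1313}+R_{1414}+R_{2323}+R_{2424}>2R_{1234}$$
for every orthonormal frame. This condition is open in the $C^2$ topology. It
holds for conformally flat metrics of positive scalar curvature, in particular
for the round cylinder $S^3\times\R$. The letter $R$ without indices denotes
the scalar curvature.

Put $M=S^1\times S^3$ and $S_0=\{1\}\times S^3$, and let $g_0$ be the product
of the unit round metrics. Let $\mathcal P$ be the space of PIC metrics on $M$
with the $C^\infty$ topology. Its components are open and path connected.
Metrics from the same component are called {\em isotopic\/}. Let $\mathcal S$
be the set of isotopy classes of (unparameterized) nonseparating spheres in
$M$. The class of a sphere $S$ is written $[S]$.

\begin{thm}[Hamilton~\cite{Hamilton}, Chen and Zhu~\cite{CZ}]\label{sphere}
A closed simply connected $4$-manifold with a PIC metric is diffeomorphic to
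$S^4$.
\end{thm}

\begin{thm}[Chen and Huang~\cite{CH}]\label{moduli}
The quotient of $\mathcal P$ by the diffeomorphism group of $M$ is path
connected. Hence every $g\in\mathcal P$ is isotopic to $f_*g_0$ for some
diffeomorphism $f$.
\end{thm}

\begin{thm}[Budney and Gabai~\cite{BG}]\label{knotted}
The set $\mathcal S$ is infinite, and the diffeomorphism group of $M$ acts on
it transitively.
\end{thm}

\begin{emf}\label{difftop}{\em Balls.\/}
The following classical facts will be used repeatedly.

a) An orientation preserving diffeomorphism of $S^3$ is isotopic to the
identity (J.~Cerf~\cite{Cerf}). So every diffeomorphism of $S^3$ extends over
the ball.

b) Removing from $S^4$ the interior of a ball leaves a ball, and removing the
interiors of two disjoint balls leaves $S^3\times[0,1]$. This follows from the
disc theorem~\cite{Palais}.

c) A sphere in a closed $4$-manifold can be isotoped off any finite union of
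disjoint balls. (Choose in each ball a small ball missing the sphere, and
expand it.)
\end{emf}

\subsection{Necks.}
An {\em $\eps$-neck with center $x$\/} in a Riemannian $4$-manifold $(N,g)$ is
an embedding of $S^3\times(-1/\eps,1/\eps)$ with two properties. The pullback
of $R(x)g$ is $\eps$-close in $C^{[1/\eps]}$ to the round cylinder of scalar
curvature one, and $x$ lies on the {\em central sphere\/} $S^3\times\{0\}$.

We fix once and for all an $\eps>0$ which is small enough for all the
statements of this section. A {\em neck point\/} is the center of a
$4\eps$-neck. On such a neck $\frac9{10}R(x)<R<\frac{11}{10}R(x)$.

\begin{prop}[Hamilton~\cite{Hamilton}]\label{cmc}
Through each neck point $x$ there passes a distinguished sphere $\Sigma_x$ of
constant mean curvature. These spheres have the following properties.

a) In any $4\eps$-neck with center $x$, the sphere $\Sigma_x$ is a $C^1$-small
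graph over the central sphere.

b) Any two of them coincide or are disjoint.

c) If $x$ is the center of an $\eps$-neck, then all nearby points $y$ are
centers of $2\eps$-necks, and the spheres $\Sigma_y$ foliate a neighborhood of
$\Sigma_x$.
\end{prop}

We call $\Sigma_x$ a {\em neck sphere\/}.

\subsection{Flows with surgery.}
Since $\pi_1(M)$ is torsion free, $M$ contains no essential incompressible
space forms. So the Ricci flow with surgery of Hamilton~\cite{Hamilton}, as
completed by Chen and Zhu~\cite{CZ} following G.~Perelman, exists for every
$g\in\mathcal P$. We use the version in which a component is discarded only
when its scalar curvature is large. The time slice at a surgery time always
means the manifold after the surgery. Here are the properties of the
construction that we need.

\begin{thm}[Hamilton~\cite{Hamilton}, Chen and Zhu~\cite{CZ}]\label{surgery}
Let $\mathcal K\subset\mathcal P$ be compact. There are constants $r>0$ and
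$C\geq1$, and numbers $\Lambda(\delta)$ tending to infinity as $\delta\to0$,
such that for each $g\in\mathcal K$ and each sufficiently small $\delta>0$
there is a Ricci flow with $\delta$-cutoff surgery, starting at $(M,g)$, with
the following properties.

a) There are finitely many surgery times. The time slices are closed, possibly
disconnected, PIC manifolds, and from the last surgery time on they are empty.
At time zero $R<r^{-2}$.

b) Let $x$ be a point of a time slice with $R(x)\geq r^{-2}$. Then
$|\partial_tR|\leq CR^2$ at $x$. Moreover, either $x$ is the center of an
$\eps$-neck, or it lies in a component with finite fundamental group, or it is
an interior point of a {\em cap\/}. A cap is a compact connected domain with
finite fundamental group, bounded by a sphere $\Sigma_y$, where $y$ is the
center of an $\eps$-neck and $R(y)\geq R(x)/C$.

c) For each surgery time $\tau$ the manifold underlying the slices just before
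$\tau$ contains a compact domain $W$ (possibly empty), lying in the open set
where the metrics converge smoothly as $t\to\tau$. Each component of
$\partial W$ is the central sphere of a $\delta$-neck of the limit metric, one
half of which lies in $W$. The slice at time $\tau$ is obtained from $W$, with
the limit metric, by attaching balls. Outside the interior of $W$ we have
$R>\Lambda(\delta)$, at time $\tau$ and at all times shortly before it.
\end{thm}

We refer to the flows given by this construction as {\em $\delta$-flows\/}. By
c), surgery does not touch the region $\{R<\Lambda(\delta)\}$, so this region
is a smooth spacetime.

\begin{thm}[Haslhofer~\cite{Haslhofer}; in dimension three~\cite{KL},
\cite{BKuniq}]\label{limit}
Let $F_j$ be $\delta_j$-flows with initial metrics $g_j\in\mathcal K$, where
$\delta_j\to0$ and $g_j\to g$. Then the $F_j$ converge to a Ricci flow
spacetime $\mathcal M(g)$ with initial slice $(M,g)$, which depends only on
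$g$.

The convergence has the following meaning. For each $\Lambda$ and all large
$j$ there is a time preserving diffeomorphism from an open subset of $F_j$
containing $\{R\leq\Lambda\}$ onto an open subset of $\mathcal M(g)$
containing $\{R\leq\Lambda\}$. Under these diffeomorphisms the difference of
the metrics of the slices tends to zero uniformly in every $C^k$ norm. At time
zero the diffeomorphisms tend to the identity of $M$.
\end{thm}

The spacetime $\mathcal M(g)$ is the singular Ricci flow of $g$. The theorem
combines two statements. First, a subsequence of the $F_j$ converges to a
singular Ricci flow. Second, an isometry between the initial slices of two
singular Ricci flows extends to an isometry of the flows.

\section{The Neck Invariant of a Metric}
\subsection{Axiomatic description of the invariant.}
By Theorem~\ref{moduli}, a function on $\mathcal P$ which is constant on
components is determined by its values on the metrics $f_*g_0$. Such a metric
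singles out the class of its round cross-section $f(S_0)$. The question is
whether this class can be different at the two ends of a path in $\mathcal P$.

\begin{thm}\label{main}
There is a unique mapping $s:\mathcal P\to\mathcal S$ such that:

1. It takes equal values on isotopic metrics.

2. $s(f_*g_0)=[f(S_0)]$ for every diffeomorphism $f$ of $M$.
\end{thm}

Theorem~\ref{main} is proved in Section~\ref{pfmain}. By
Theorem~\ref{knotted}, $s$ is a surjection onto an infinite set, and we get
the following.

\begin{cor}\label{infinite}
The space of metrics of positive isotropic curvature on $S^1\times S^3$ has
infinitely many components.
\end{cor}

\begin{thm}\label{complete}
For $g,g'\in\mathcal P$, conditions \textrm{I} and \textrm{II} below are
equivalent.
\begin{description}
\item[\textrm{I}] $s(g)=s(g')$.
\item[\textrm{II}] The metric $g'$ is isotopic to $h_*g$ for some
diffeomorphism $h$ of $M$ supported in a ball.
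\end{description}
\end{thm}

Theorem~\ref{complete} is proved in Section~\ref{pfcomplete}.

\begin{remarks}
We do not decide whether a diffeomorphism supported in a ball can move a
component of $\mathcal P$. Nor do we decide whether our components remain
distinct in the larger space of metrics of positive scalar curvature.

Corollary~\ref{infinite} does not depend on Theorem~\ref{moduli}, which serves
only to extend $s$ from the components of the metrics $f_*g_0$ to all of
$\mathcal P$.
\end{remarks}

\subsection{Ricci flow interpretation of the invariant.}
Fix a compact $\mathcal K\subset\mathcal P$ and the constants $r$ and $C$ of
Theorem~\ref{surgery}. Put
\begin{equation}\label{constants}
\lambda=8r^{-2},\qquad \mu=8C\lambda .
\end{equation}
From now on $\delta$ is so small that $\delta<\eps/100$ and
$\Lambda(\delta)>4\mu$. Let $F$ be a $\delta$-flow with initial metric in
$\mathcal K$.

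\begin{prop}\label{component}
There is a surgery time $T$ of $F$ with the following properties. For
$t\geq T$ all components of the slice at time $t$ are simply connected. For
$t<T$ exactly one component $M_t$ is not simply connected, and it is
diffeomorphic to $M$. At a surgery time $\tau<T$, both $M_\tau$ and $M_t$,
for $t$ just before $\tau$, are obtained by attaching balls to the same
component $W_0$ of $W$.
\end{prop}

Proposition~\ref{component} is proved in Section~\ref{pfcomponent}.

\begin{emf}\label{marking}{\em The class of a sphere in $M_t$.\/}
Between surgery times the manifold $M_t$ stays the same. At a surgery time
$\tau<T$ the identity of $W_0$ extends to a diffeomorphism from the old
manifold to the new one, by~\ref{difftop}.a. The resulting bijection between
isotopy classes of spheres is independent of the extension, since
by~\ref{difftop}.c each class has a representative in $W_0$. Composing these
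bijections, we assign a class $[S]\in\mathcal S$ to each nonseparating sphere
$S\subset M_t$.

By construction, $[S_t]$ is constant for any smooth family of nonseparating
spheres $S_t\subset M_t$ which passes through the interior of $W_0$ at the
surgery times.
\end{emf}

\begin{defin}[of an essential point]
A point $x\in M_t$, where $t<T$, is {\em essential\/} if $R(x)>r^{-2}$, the
point $x$ is a neck point, and $\Sigma_x$ does not separate $M_t$.
\end{defin}

\begin{prop}\label{essential}
The flow $F$ has essential points with $R\geq\lambda$. The class
$[\Sigma_x]\in\mathcal S$ is the same for all essential points $x$ of $F$.
\end{prop}

Proposition~\ref{essential} is proved in Section~\ref{pfessential}. We write
$s(F)$ for this class.

\begin{thm}\label{deform}
Let $\mathcal K$ be the image of a path in $\mathcal P$. There is a
$\delta_0>0$ such that $s(F)$ is the same for all $\delta$-flows $F$ with
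$\delta<\delta_0$ and initial metric in $\mathcal K$.
\end{thm}

Theorem~\ref{deform} is proved in Section~\ref{pfdeform}.

\section{Proofs}
\subsection{Proof of Theorem~\ref{main}}\label{pfmain}
In view of Theorem~\ref{moduli}, we have only to show that
$[f(S_0)]=[f'(S_0)]$ whenever $f_*g_0$ and $f'_*g_0$ are joined by a path in
$\mathcal P$. Let $\mathcal K$ be the image of this path.

Under the Ricci flow starting at $f_*g_0$ the metric remains a product. The
circle keeps its length, and the round factor shrinks until the whole manifold
disappears. Shortly before this moment every point is essential, and the neck
spheres are the spheres $f(\{\theta\}\times S^3)$. Hence $s(F)=[f(S_0)]$ for
the $\delta$-flow $F$ starting at $f_*g_0$. In the same way
$s(F')=[f'(S_0)]$ for the one starting at $f'_*g_0$. For small $\delta$ these
classes are equal by Theorem~\ref{deform}.
\qed

\subsection{Proof of Proposition~\ref{component}}\label{pfcomponent}
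It is not known that every separating sphere in $M$ bounds a ball. For neck
spheres the curvature condition settles this.

\begin{lem}\label{standard}
Let $N$ be a PIC manifold diffeomorphic to $M$.

a) A separating neck sphere in $N$ has exactly one simply connected side, and
this side is a ball. In particular, a cap in $N$ is a ball.

b) Any two nonseparating neck spheres in $N$ are isotopic.

c) Let $K\subset N$ be a compact connected domain which is not simply
connected. If each component of $\partial K$ is isotopic to a neck sphere,
then $N$ is obtained from $K$ by attaching balls.
\end{lem}

\begin{emf}{\em Proof of Lemma~\ref{standard}.\/}
Cut $N$ along finitely many disjoint spheres. Then $\pi_1(N)=\Z$ is the free
product of the fundamental groups of the pieces and of the fundamental group
of the dual graph. Exactly one of these factors is nontrivial, and it is $\Z$.

Let $P$ be a simply connected piece bounded by neck spheres. To each boundary
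sphere attach a separate copy of the outer half of its neck. On this half
interpolate between the given metric and the exact round cylinder. The result
is $C^2$-close to the cylinder, so it is PIC. Close each cylindrical end by a
convex rotationally symmetric ball, which is conformally flat and has positive
scalar curvature. We obtain a closed simply connected PIC manifold, which is
$S^4$ by Theorem~\ref{sphere}. So $P$ is the complement in $S^4$ of the
interiors of disjoint balls, one for each component of $\partial P$. By
\ref{difftop}.b, $P$ is a ball if $\partial P$ is connected, and is
$S^3\times[0,1]$ if $\partial P$ has two components.

A separating sphere gives two pieces, with groups $\Z$ and $1$. This proves
a).

Two distinct nonseparating neck spheres are disjoint by~\ref{cmc}.b. The dual
graph has two nonseparating edges and first Betti number at most one, so it is
a circle. Hence both pieces are simply connected, and both are products. This
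proves b).

In c) the nontrivial factor is $\pi_1(K)$. So the dual graph is a tree, and
each component of $\partial K$ cuts off a simply connected piece. This piece
is a ball by a).
\qed
\end{emf}

\begin{emf}{\em Induction over the surgery times.\/}
At a surgery time $\tau$ each new component has the fundamental group of a
component of $W$, which is a free factor of the group of an old component. So
simply connected components give rise only to simply connected ones, and $M_t$
contains at most one component $W_0$ of $W$ which is not simply connected.

If there is no such $W_0$, put $T=\tau$. This happens at some surgery time,
since the flow becomes extinct. Suppose that $W_0$ exists. For $t$ just before
$\tau$ the components of $\partial W_0$ are central spheres of $\eps$-necks in
$M_t$. By~\ref{cmc}.a and Lemma~\ref{standard}.c, $M_t$ is $W_0$ with balls
attached. The same holds for $M_\tau$ by~\ref{surgery}.c, and the two
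manifolds are diffeomorphic by~\ref{difftop}.a.
\qed
\end{emf}

\subsection{Proof of Proposition~\ref{essential}}\label{pfessential}
The proposition rests on two lemmas. The first says that, in the absence of
essential points, high curvature is confined to balls. The second says that
essential points persist.

\begin{lem}\label{core}
Let $\rho>r^{-2}$, and suppose that $M_t$ has no essential points with
$R\geq\rho$. Then there is a compact connected domain $K\subset M_t$ such
that:

a) $M_t$ is obtained from $K$ by attaching balls.

b) $R<\rho$ on $K$, and $R\geq\rho/(2C)$ on $\partial K$.

c) Each component of $\partial K$ is a sphere $\Sigma_y$, where $y$ is the
center of a $2\eps$-neck.
\end{lem}

\begin{lem}\label{persist}
Let $x\in M_{t_0}$ be essential. Then the worldline of $x$ is defined and
consists of essential points on an interval $(t_-,T)$ containing $t_0$, where
$t_->0$. Along it the class $[\Sigma_x]$ is constant, $R$ is continuous and
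increasing, and $R\to r^{-2}$ as $t\to t_-$.
\end{lem}

\begin{emf}{\em Deduction of the proposition.\/}
Take $t$ just before $T$, and suppose that $M_t$ has no essential points with
$R\geq\lambda$. Let $K$ be given by Lemma~\ref{core} for $\rho=\lambda$. Since
$\lambda<\Lambda(\delta)$, the domain $K$ lies in the domain $W$ of the
surgery at time $T$. The homomorphism $\pi_1(K)\to\pi_1(M_t)$ is onto, so the
component of $W$ containing $K$ is not simply connected. This contradicts the
definition of $T$.

By Lemma~\ref{persist}, any two essential points can be followed forward to a
common time without changing their classes. At that time the classes agree by
Lemma~\ref{standard}.b.
\qed
\end{emf}

\begin{emf}{\em Proof of Lemma~\ref{core}.\/}
Let $x\in M_t$ and $R(x)\geq\rho$. We claim that $x$ is an interior point of a
ball whose boundary is a sphere as in c), on which $R\geq\rho/(2C)$. Apply
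\ref{surgery}.b. If $x$ is inside a cap, then the cap is such a ball by
Lemma~\ref{standard}.a. Otherwise $x$ is the center of an $\eps$-neck. Since
$x$ is not essential, $\Sigma_x$ separates and so bounds a ball. A nearby leaf
$\Sigma_y$ outside this ball (see~\ref{cmc}.c) bounds the required one.

Cover the compact set $\{R\geq\rho\}\subset M_t$ by the interiors of finitely
many such balls. Their boundaries are equal or disjoint by~\ref{cmc}.b. Two of
these balls with the same boundary coincide, by Lemma~\ref{standard}.a. Two
balls $D$, $D'$ with disjoint boundaries are disjoint, or nested, or cover
$M_t$. The last case is impossible, because the complement of $D$ carries
$\pi_1(M_t)$ and so does not fit into $D'$. Hence the maximal balls of the
cover are disjoint. Let $K$ be the complement of their interiors.
\qed
\end{emf}

\begin{emf}{\em Proof of Lemma~\ref{persist}.\/}
We start with an observation.

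$(*)$ {\em An essential point $x$ does not lie in a ball bounded by a neck
sphere.\/}

Indeed, otherwise $\Sigma_x$ would be contained in this ball by~\ref{cmc}.b,
and so would separate. In particular $x$ is not in a cap. By~\ref{surgery}.b,
every essential point is therefore the center of an $\eps$-neck, and not only
of a $4\eps$-neck.

Now follow a worldline over an interval of time on which $R>r^{-2}$ along it.
Suppose first that the interval contains no surgery times. An $\eps$-neck at
some time gives a $2\eps$-neck, with the same central sphere, at all
sufficiently close times. How close they have to be is uniform on compact
subintervals, since the metrics vary smoothly on a closed manifold. By the
previous paragraph and~\ref{cmc}.a, the set of times at which the point is
essential is both open and closed in the interval, and $[\Sigma_x]$ is locally
constant on it.

Next let $\tau<T$ be a surgery time. We claim that, at time $\tau$ and at all
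times shortly before it, the $\eps$-neck of an essential point $x$ lies in the
interior of $W_0$. Suppose that this neck meets a component of $\partial W_0$.
Then $R(x)$ is within a factor of two of the scalar curvature on this
component. So, on the scale of the corresponding $\delta$-neck, $x$ is at
distance less than $3/\eps$ from it. Take a point $y$ in the half of the
$\delta$-neck contained in $W_0$, at distance $1/(2\delta)>50/\eps$ from the
central sphere. Then $y$ is a neck point and $\Sigma_y$ is parallel to the
central sphere. By Proposition~\ref{component}, $\Sigma_y$ bounds a ball, and
this ball contains $x$. This contradicts $(*)$. Thus the neck of $x$ misses
$\partial W_0$. It contains a nonseparating sphere, so it is not inside one of
the attached balls, and the claim follows.

On $W_0$ the metrics are smooth up to time $\tau$ from both sides, and agree
at $\tau$. So an essential worldline is neither ended nor started by the
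surgery, and the open and closed argument applies across $\tau$ as well. The
class $[\Sigma_x]$ is preserved by~\ref{marking}.

Finally, at a neck point
$$\partial_tR=\Delta R+2|\operatorname{Ric}|^2>0,$$
since on the round cylinder the right hand side equals $\frac23R^2$ and $\eps$
is small. So the inequality $R>r^{-2}$ is preserved in the forward direction,
and the point stays essential until time $T$. In the backward direction it
stays essential until $R$ has dropped to $r^{-2}$. This happens at a positive
time, by~\ref{surgery}.a.
\qed
\end{emf}

\subsection{Proof of Theorem~\ref{deform}}\label{pfdeform}
Two flows with close initial metrics may have very different surgeries, and
Theorem~\ref{limit} compares them only where the curvature is bounded. The
point of the next lemma is that this is enough. Recall from~\eqref{constants}
that $\mu$ does not depend on $\delta$.

\begin{lem}\label{compare}
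Let $F$ be a $\delta$-flow and $F'$ a $\delta'$-flow, with initial metrics in
$\mathcal K$. Let $\Phi$ be a time preserving embedding of a neighborhood of
the set $\{R\leq2\mu\}$ of $F$ into the set $\{R<4\mu\}$ of $F'$. Suppose
that:

a) At time zero $\Phi$ is a diffeomorphism of $M$ isotopic to the identity.

b) If $x$ is the center of a $2\eps$-neck and $\lambda/2\leq R(x)\leq\mu$,
then $R(\Phi(x))>r^{-2}$, and $\Phi$ takes the middle half of this neck to a
$4\eps$-neck with center $\Phi(x)$.

Then $s(F)=s(F')$.
\end{lem}

\begin{emf}{\em Deduction of the theorem.\/}
We claim that each $g\in\mathcal K$ has a neighborhood $U$ in $\mathcal K$ and
a number $\delta_g>0$, such that $s(F)$ is the same for all $\delta$-flows
with $\delta<\delta_g$ starting in $U$. If not, there are two sequences of
flows $F_j$ and $F_j'$ with $s(F_j)\neq s(F'_j)$, whose initial metrics tend
to $g$ and whose surgery parameters tend to zero. By Theorem~\ref{limit} both
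sequences converge to $\mathcal M(g)$. Take $\Lambda=3\mu$ in that theorem,
and compose the diffeomorphism for $F_j$ with the inverse of the one for
$F'_j$. For large $j$ the composition is defined near $\{R\leq2\mu\}$, and is
arbitrarily close to an isometry of slices in every $C^k$ norm. So it
satisfies the assumptions of Lemma~\ref{compare}, which is a contradiction.

Since $\mathcal K$ is compact and connected, the claim implies the theorem.
\qed
\end{emf}

\subsection{Proof of Lemma~\ref{compare}}
Objects belonging to $F'$ are marked with a prime, and $\Phi_t$ denotes the
restriction of $\Phi$ to time $t$.

\begin{emf}\label{time}{\em Choice of the time.\/}
Let $t_1$ be the infimum of the times at which $F$ has an essential point with
$R\geq\lambda$. Such times exist by Proposition~\ref{essential}. Take such a
point at a time less than $t_1+1/(C\lambda)$, and use Lemma~\ref{persist} to
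follow it backwards until $R=\lambda/2$. By~\ref{surgery}.b we have
$|\partial_t(1/R)|\leq C$ on the way, so this takes time at least
$1/(C\lambda)$. We arrive at an essential point $x_*\in M_{t_*}$ with
$R(x_*)=\lambda/2$ and $t_*<t_1$.

Thus for all $t\in[0,t_*]$ the assumption of Lemma~\ref{core} holds for every
$\rho\geq\lambda$.
\end{emf}

\begin{emf}\label{psi}{\em Comparison at a fixed time.\/}
For each $t\in[0,t_*]$ choose a domain $K_t^+\subset M_t$ as in
Lemma~\ref{core} with $\rho=\mu$. Then
\begin{equation}\label{wall}
R<\mu\ \text{ on }K^+_t,\qquad R\geq4\lambda\ \text{ on }\partial K^+_t.
\end{equation}
The domain $K_t^+$ contains a sphere and a loop crossing it once, and so does
$\Phi_t(K^+_t)$. Hence the component of the slice of $F'$ containing
$\Phi_t(K^+_t)$ is not simply connected. This means that $t<T'$ and that this
component is $M'_t$.

By assumption b) and~\ref{cmc}.a, the boundary spheres of $\Phi_t(K^+_t)$ are
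isotopic to neck spheres. Lemma~\ref{standard}.c shows that $M'_t$ is obtained
from $\Phi_t(K^+_t)$ by attaching balls. So, by~\ref{difftop}.a, the
restriction of $\Phi_t$ to $K^+_t$ extends to a diffeomorphism
$M_t\to M'_t$. With the identifications of~\ref{marking} for the two flows, it
induces a bijection $\psi_t:\mathcal S\to\mathcal S$ such that
\begin{equation}\label{psieq}
\psi_t([S])=[\Phi_t(S)]\quad\text{for every nonseparating sphere }
S\subset K^+_t.
\end{equation}
By assumption a), $\psi_0$ is the identity.

Note that~\eqref{psieq} applies to every nonseparating sphere $S\subset M_t$
on which $R<4\lambda$. Indeed, such a sphere misses $\partial K^+_t$
by~\eqref{wall}, and it cannot lie in one of the attached balls.
\end{emf}

\begin{emf}{\em Independence of the time.\/}
Fix $\sigma\in\mathcal S$ and $t_0\in[0,t_*]$. By Lemma~\ref{core} with
$\rho=\lambda$ and by~\ref{difftop}.c, the class $\sigma$ is represented by a
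sphere $S\subset M_{t_0}$ on which $R<\lambda$. Moving it along the worldlines
we get spheres $S_t\subset M_t$, for $t\in[0,t_*]$ near $t_0$, on which
$R<2\lambda$. The smooth families $S_t$ and $\Phi_t(S_t)$ are not touched by
the surgeries of their flows. By~\ref{marking}, $[S_t]=\sigma$ and
$[\Phi_t(S_t)]$ does not depend on $t$. By~\ref{psi}, the latter class is
$\psi_t(\sigma)$.

So $\psi_t(\sigma)$ is a locally constant function of $t\in[0,t_*]$, and
therefore $\psi_{t_*}$ is the identity.
\end{emf}

\begin{emf}{\em Conclusion.\/}
On $\Sigma_{x_*}$ we have $R<\lambda$. Hence $\Phi(\Sigma_{x_*})$ is a
nonseparating sphere in $M'_{t_*}$, and
$$[\Phi(\Sigma_{x_*})]=\psi_{t_*}([\Sigma_{x_*}])=s(F).$$
As shown in the proof of Lemma~\ref{persist}, the essential point $x_*$ is the
center of an $\eps$-neck. By assumption b), the point $x'=\Phi(x_*)$ is a neck
point with $R(x')>r^{-2}$. By~\ref{cmc}.a, the spheres $\Sigma_{x'}$ and
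$\Phi(\Sigma_{x_*})$ are graphs over the same central sphere, so they are
isotopic. Thus $x'$ is an essential point of $F'$, and
$s(F')=[\Sigma_{x'}]=s(F)$.
\qed
\end{emf}

\subsection{Proof of Theorem~\ref{complete}}\label{pfcomplete}
Theorems~\ref{moduli} and~\ref{main} give $s(h_*g)=h(s(g))$ for every
diffeomorphism $h$ and every $g\in\mathcal P$. By~\ref{difftop}.c, a
diffeomorphism supported in a ball acts trivially on $\mathcal S$. So
\textrm{II} implies \textrm{I}. For the converse we need one particular
diffeomorphism.

\begin{emf}\label{twist}{\em The twist.\/}
Write $S^1=\R/2\pi\Z$. Let $A_\theta$ be the rotation of $S^3\subset\R^4$ by
the angle $\theta$ in a fixed coordinate plane, and let $p\in S^3$ be a point
fixed by all the $A_\theta$. Put $\omega(\theta,y)=(\theta,A_\theta y)$.

The metric $\omega_*g_0$ is isotopic to $g_0$. To see this, push the product
metric on $\R\times S^3$ forward by $(\theta,y)\mapsto(\theta,A_{u\theta}y)$,
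where $u\in[0,1]$. The resulting metric is invariant under translations in
$\theta$, so it descends to $M$. It is locally isometric to the round
cylinder, so it is PIC. For $u=0$ we get $g_0$, and for $u=1$ we get
$\omega_*g_0$.
\end{emf}

\begin{emf}{\em \textrm{I} implies \textrm{II}.\/}
Let $s(g)=s(g')$. By Theorem~\ref{moduli} we may assume that $g=f_*g_0$ and
$g'=f'_*g_0$. Put $k=f^{-1}f'$, so that $k(S_0)$ is isotopic to $S_0$. The
component of $k_*g_0$ does not change if we isotope $k$, or compose it on the
right with an isometry of $g_0$ or, by~\ref{twist}, with a diffeomorphism
isotopic to $\omega$. We simplify $k$ by these operations.

First arrange that $k(S_0)=S_0$. Using reflections of the two factors, make
$k$ preserve the orientation and the coorientation of $S_0$. By
\ref{difftop}.a and the uniqueness of collars we may then assume that $k$ is
the identity near $S_0$. Now view $k$ as a diffeomorphism of $[0,2\pi]\times
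S^3$ which is the identity near the boundary.

The arc $\alpha=[0,2\pi]\times\{p\}$ and its image are homotopic relative to
their ends. By general position in dimension four they are isotopic, so we may
assume that $k$ fixes $\alpha$ pointwise. The derivative of $k$ on the normal
bundle of $\alpha$ defines an element of $\pi_1(SO(3))=\Z_2$. If this element
is nontrivial, we cancel it by composing with $\omega$, reparameterized so as
to be the identity near $S_0$. By the uniqueness of tubular neighborhoods, $k$
is now isotopic to a diffeomorphism $k_1$ which is the identity near
$S_0\cup\alpha$. The complement of a thin open regular neighborhood of
$S_0\cup\alpha$ is a ball, and $k_1$ is supported in it.

We have shown that $k_*g_0$ is isotopic to $(k_1)_*g_0$. Hence $g'=f_*k_*g_0$
is isotopic to $h_*g$, where $h=fk_1f^{-1}$ is supported in a ball.
\qed
\end{emf}

\end{document}
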